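\documentclass[11pt]{article}

\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\title{A cubic lower bound for universal traversal sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{definition}
  \newtheorem{defin}{Definition}[section]
\theoremstyle{plain}
  \newtheorem{thm}[defin]{Theorem}
  \newtheorem{mainthm}{Theorem}
  \newtheorem{prop}[defin]{Proposition}
  \newtheorem{coro}[defin]{Corollary}
  \newtheorem{lemma}[defin]{Lemma}
  \newtheorem{claim}[defin]{Claim}
\theoremstyle{remark}
  \newtheorem{remark}[defin]{Remark}

\begin{document}

\maketitle

\begin{abstract}
  We prove that a universal traversal sequence for $d$-regular graphs on
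  $n$ vertices has length $\Omega(dn^3)$ whenever $3\le d\le n/3-2$.  This
  matches the probabilistic upper bound $O(dn^3\log n)$ up to the
  logarithm.  For universal exploration sequences we obtain the lower bound
  $\Omega(nm^2)$ on graphs with $n$ vertices and $m$ edges, which is again
  sharp up to a logarithm, and the exact order $n^3$ on planar graphs of
  maximum degree three.
\end{abstract}

\section{Introduction}

A universal traversal sequence is a list of directions that leads a walker
through all the vertices of every connected $d$-regular graph on $n$
vertices, however the edges at each vertex are numbered and wherever the
walk starts.  (Definitions are given in Section~\ref{S:prelim}.)  The
notion was proposed by Cook as a way of deciding connectivity with little
memory.  A variant, the \emph{universal exploration sequences} of Kouck\'y
\cite{Kou}, appears in Reingold's work on connectivity in logarithmic space
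\cite{Rei} and is a standard tool for exploration and rendezvous in
anonymous networks \cite{TZ}.

The basic quantitative problem is to determine the length $U(d,n)$ of a
shortest universal traversal sequence.  Aleliunas, Karp, Lipton, Lov\'asz
and Rackoff \cite{AKLLR} showed in 1979 that a random sequence of length
$O(d^2n^3\log n)$ is universal.  Kahn, Linial, Nisan and Saks \cite{KLNS}
proved that regular graphs have cover time $O(n^2)$, which improves this to
\begin{equation}\label{E:upper}
  U(d,n)=O(dn^3\log n).
\end{equation}

Lower bounds have to deal with sequences that are far from random.  The
early ones, due to Bar-Noy, Borodin, Karchmer, Linial and Werman
\cite{BBKLW}, have order $n\log n$ when $d$ is fixed.  Borodin, Ruzzo and
Tompa \cite{BRT} used double covers and linear algebra to prove
\begin{equation}\label{E:BRT}
  U(d,n)=\Omega\big(d^2n^2+dn^2\log(n/d)\big),\qquad 3\le d\le n/3-2,
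\end{equation}
which is nearly sharp when $d$ is proportional to $n$.  Tompa \cite{Tom}
combined their argument with a bound on the number of times a sequence can
run from one end of a chain to the other, and obtained
$\Omega(d^{0.71}n^{2.29})$.  Finer analyses of short chains raised the
exponent of $n$ to $2.43$ (Buss and Tompa \cite{BT}) and then to $2.51$ (Dai
and Flannery \cite{DF}).  The resulting bound $\Omega(d^{0.49}n^{2.51})$ is
the best one that we know of.

These results leave the following question: is the exponent $3$ in
\eqref{E:upper} the true one, or can a carefully designed sequence explore
sparse graphs polynomially faster than a random sequence?

\subsection{Statement of results}

We show that the exponent is $3$.  The method comes from the study of random
walks on groups acting on rooted trees.  Amir, Angel, Matte Bon and Vir\'ag
\cite{AAMV} bound the information collected by a walk in a Schreier graph by
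the number of its \emph{traverses} between two distant regions.  They then
start the walk at a uniform point and bound the number of traverses by means
of the effective resistance.  We follow the same plan.  The new ingredient is
a random graph for which the resistance bound on traverses holds for
\emph{every} fixed sequence of steps, and not only for a random sequence.

\begin{mainthm}\label{T:UTS}
  There is an absolute constant $c>0$ such that
  \[
  U(d,n)\ge c\,dn^3
  \]
  whenever $3\le d\le n/3-2$ and $dn$ is even.
\end{mainthm}

Together with \eqref{E:upper}, this determines $U(d,n)$ up to a factor
$O(\log n)$ in the whole range.  The theorem follows from an estimate on the
probability of missing a vertex, in which no logarithm is lost.  We call a
$d$-regular graph \emph{properly coloured} if its edges are labelled by
$\{0,\dots,d-1\}$ so that each label occurs once at each vertex.

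\begin{mainthm}\label{T:prob}
  Let $d\ge3$ and $n\ge 324d$.  There is a random connected, properly
  coloured $d$-regular graph with at most $n$ vertices, together with a
  random starting vertex and a random target vertex, such that for every
  word $w$ of length $T\le 10^{-10}dn^3$,
  \[
  \P(\text{the walk directed by $w$ misses the target})
  \ge \tfrac18\exp\big(-10^6\,T/n^2\big).
  \]
\end{mainthm}

By \cite{KLNS}, simple random walk misses the target with probability at
most $2\exp(-cT/n^2)$.  Thus on these graphs no sequence does better than
simple random walk, except for the values of the constants.

Memory does not help either.  Consider an agent that cannot mark or
recognise vertices, but that sees the degree of the current vertex and the
label of the edge by which it arrived.  In a properly coloured regular graph
these observations carry no information.  The moves of the agent therefore
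form a (possibly random) word that is independent of the graph, and
Theorem~\ref{T:prob} gives the following.

\begin{coro}
  Let $d\ge3$ and $n\ge324d$.  A deterministic agent with unlimited memory
  needs $\Omega(dn^3)$ moves to visit all vertices of every connected
  $d$-regular graph with at most $n$ vertices.  A randomised agent that may
  fail with probability $\delta\le1/16$ needs
  $\Omega\big(n^2\min\{\log(1/\delta),\,dn\}\big)$ moves.
\end{coro}

Exploration sequences make sense for graphs that are not regular.  Let
$X(n,m)$ be the length of a shortest universal exploration sequence for
connected graphs with at most $n$ vertices and at most $m$ edges.

\begin{mainthm}\label{T:UXS}
  There are absolute constants $c,C>0$ such that for
  $3\le n\le m\le\binom n2$,
  \[
  c\,nm^2\le X(n,m)\le C\,nm^2\log n.
  \]
  Moreover, a shortest universal exploration sequence for connected planar
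  graphs with at most $n$ vertices and degrees at most three has length
  between $cn^3$ and $Cn^3$.
\end{mainthm}

The upper bounds here come from the argument of \cite{AKLLR}; the lower
bounds are our contribution.  In particular the familiar bound
$O(n^5\log n)$ for all graphs with at most $n$ vertices is sharp up to the
logarithm.

\bigskip

Three things are left open.  The first is the factor $\log n$.  The union
bound behind \eqref{E:upper} runs over $n^{\Theta(dn)}$ graphs, whereas
double covers supply only $2^{\Theta(dn)}$ of them.  The second is the case
$d=2$, since a cycle has too few covers for our construction.  The third is
the range $d>n/3-2$, which includes the complete graphs studied in
\cite{AAR}.

\subsection{Preliminaries on universal sequences}\label{S:prelim}

All graphs are finite, undirected and simple.  A \emph{labelling} of a graph
numbers the edges at each vertex $v$ by $0,\dots,\deg v-1$.  The two ends of
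an edge may receive different numbers.

A word $w=w_1\cdots w_T$ over $\{0,\dots,d-1\}$ and a starting vertex direct
a walk in any labelled $d$-regular graph: at step $t$ the walker leaves its
current vertex by the edge numbered $w_t$ there.  The word is a
\emph{universal traversal sequence} if this walk visits every vertex, for
every connected labelled $d$-regular graph with exactly $n$ vertices and
every starting vertex.

An \emph{exploration sequence} is a sequence of integers
$x=(x_1,\dots,x_T)$.  A walker that has arrived at $v$ by the edge numbered
$i$ at $v$ leaves, at step $t$, by the edge numbered $i+x_t$ modulo $\deg v$.
The initial data are a vertex and an edge by which the walker is deemed to
have arrived there.  The sequence is \emph{universal} for a class of
connected graphs if the walk visits every vertex, for every graph in the
class, every labelling and all initial data.

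\subsection{Structure of the paper and overview of the proofs}

Section~\ref{S:maps} describes labelled graphs as Schreier graphs, and sets
up the operations of gluing and of taking double covers.

Section~\ref{S:tools} contains the main construction.  We build a random
graph with two terminals and $O(R)$ vertices such that, for any fixed
sequence of length $T$, all walks together traverse it $O(T/R)$ times in
expectation.  It is built by repeatedly attaching a small comb at one end and
passing to a random double cover.  Each step roughly doubles the size, and
turns about half of the traverses into U-turns.  The use of symmetry to force
U-turns goes back to the groups of Grigorchuk \cite{Gri}.  It was made
explicit by Nekrashevych \cite{Nek}, and Bartholdi, Nekrashevych and Zheng
\cite{BNZ} used it, by averaging over homomorphisms to $\Z/2\Z$, to count the
traverses of arbitrary words.  The point added here is that the combs can be
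allowed to grow, which gives the optimal rate $1/R$.  The section ends with a
probabilistic form of the argument of Borodin, Ruzzo and Tompa
\cite{BRT,Tom}: a walk with few traverses misses part of a random double
cover.

In Section~\ref{S:UTS} we prove Theorems~\ref{T:UTS} and~\ref{T:prob}.  For
bounded degree the count is as follows.  All walks together make $O(T/n)$
traverses, so a walk with a uniform starting point makes $O(T/n^2)$.  Each
traverse imposes at most one linear condition on a space of double covers
whose dimension has order $n$.  Hence a vertex can be hidden as long as
$T/n^2$ is a small multiple of $n$.  The dependence on $d$ comes from working
with covers of a dense graph, as in \cite{BRT,Tom}.

Section~\ref{S:UXS} contains the proof of Theorem~\ref{T:UXS}.

\section{Maps and their double covers}\label{S:maps}

\subsection{Maps as Schreier graphs}

A \emph{dart} of a graph is a pair consisting of a vertex and an edge
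incident to it.  A \emph{map} is a connected graph with a cyclic order on the
darts at each vertex.  Two permutations act on the right on the darts of a
map.  The \emph{rotation} $r$ sends a dart to the next dart at the same
vertex.  The \emph{flip} $a$ is the involution that exchanges the two darts
of each edge.  The group $\langle a,r\rangle$ acts transitively, because the
graph is connected.

A labelling determines a cyclic order at each vertex, and every map arises in
this way.  If we record the position of a walker by the dart at which it
arrived, then the walk directed by an exploration sequence $x$ is given by
\begin{equation}\label{E:walk}
  \xi_t=\xi_{t-1}\cdot r^{x_t}a,\qquad 1\le t\le T.
\end{equation}
Each step is a permutation of the darts.  Hence walks that start at different
darts occupy different darts at every time.

\subsection{Pieces}

\begin{defin}
  A \emph{piece} is a connected graph with one or two additional half-edges,
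  called \emph{terminals}, and with a cyclic order on the darts at each
  vertex.  Terminals count as darts and contribute to degrees.  If there are
  two terminals, one is called left and the other right.
\end{defin}

In a piece $r$ is defined on all darts, and $a$ on all darts other than the
terminals.  Two disjoint pieces are \emph{glued} by joining a terminal of one
and a terminal of the other into an edge.

\begin{defin}\label{D:comb}
  The \emph{comb} $C_k$ consists of a path $u_1,\dots,u_k$ and $k$ disjoint
  triangles, with an edge from $u_i$ to one vertex of the $i$th triangle for
  each $i$.  It has one terminal, at $u_1$.  We fix the cyclic orders
  arbitrarily, and we mark one edge in each triangle.
\end{defin}

The comb has $4k$ vertices, all of degree at most three.

\subsection{Double covers}\label{S:covers}

Let $G$ be a connected graph.  A non-empty set $K$ of edges is a set of
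\emph{switches} if $G$ remains connected when $K$ is removed.  Given
$\varphi\in\F_2^K$, extended by zero to the other edges, let $G^\varphi$ be
the graph with vertex set $V(G)\times\F_2$ in which each edge $e=\{u,v\}$ of
$G$ lifts to the two edges
\[
\{(u,\eps),(v,\eps+\varphi(e))\},\qquad \eps\in\F_2.
\]
We call the second coordinate the \emph{sheet}.  The graph $G^\varphi$ is
simple.  If $\varphi\ne0$ it is also connected, since each sheet is connected
and some edge joins the two sheets.  Proper colourings, cyclic orders and
terminals all lift to $G^\varphi$.  The walks directed by a given sequence in
$G^\varphi$ are then exactly the lifts of the walks that it directs in $G$.

The \emph{parity vector} $\pi(\gamma)\in\F_2^K$ of a walk $\gamma$ in $G$
records, modulo two, how often $\gamma$ crosses each switch.  A lift of
$\gamma$ begins and ends on different sheets if and only if
$\langle\varphi,\pi(\gamma)\rangle=1$.

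By a \emph{random double cover} we always mean $G^\varphi$ with $\varphi$
uniform in $\F_2^K\setminus\{0\}$.

\section{Tools for counting traverses}\label{S:tools}

Throughout this section $x=(x_1,\dots,x_T)$ is an arbitrary sequence of
integers.  The laws of the random objects that we construct do not depend
on~$x$.

\subsection{Passages and traverses}

\begin{defin}
  A \emph{passage} of a piece $P$ consists of times $1\le s<t\le T$ and darts
  $\xi_s,\dots,\xi_{t-1}$ of $P$ such that
  \begin{enumerate}
  \item $\xi_s$ is a terminal, called the \emph{entrance};
  \item for $s<u<t$, the dart $\xi_{u-1}\cdot r^{x_u}$ is not a terminal and
    $\xi_u=\xi_{u-1}\cdot r^{x_u}a$;
  \item $\xi_{t-1}\cdot r^{x_t}$ is a terminal, called the \emph{exit}.
  \end{enumerate}
  A passage is a \emph{traverse} if its entrance and exit are different.  We
  write $N_x(P)$ for the number of traverses of $P$.
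\end{defin}

Thus a passage is the trajectory of a walker that enters $P$ at step $s$ and
first leaves it at step $t$.  The number $N_x(P)$ takes every possible entry
time into account, so it does not depend on what is glued to $P$.  A passage
is determined by $s$ and by its entrance, and therefore
\begin{equation}\label{E:trivial}
  N_x(P)\le 2T.
\end{equation}

\begin{remark}\label{R:disjoint}
  A passage is determined by any one of the pairs $(u,\xi_u)$.  Indeed its
  future is determined by conditions 2 and 3.  As for its past, if $\xi_u$ is
  a terminal then $u=s$, and otherwise $\xi_{u-1}=\xi_u\cdot ar^{-x_u}$.
  Hence two different passages of a piece never occupy the same dart at the
  same time.
\end{remark}

\subsection{Folding a piece}

\begin{defin}
  Let $P$ be a piece with two terminals and let $k\ge1$.  Glue $C_k$ to the
  right terminal of $P$, obtaining a piece $Q$ with one terminal.  Take the
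  $k$ marked edges of the comb as switches.  The \emph{random $k$-fold} of
  $P$ is the random double cover $Q^\varphi$.  Its left and right terminals
  are the lifts of the terminal of $Q$ to sheets $0$ and $1$.
\end{defin}

The fold consists of two copies of $P$, glued by their right terminals to a
connected double cover of the comb.

\begin{lemma}\label{L:fold}
  If $P'$ is the random $k$-fold of $P$, then
  \[
  \E N_x(P')\le\frac{1}{2(1-2^{-k})}\,N_x(P).
  \]
\end{lemma}

\begin{proof}
  Call a passage of $Q$ \emph{deep} if it visits the comb.  The part of a
  deep passage that precedes its first visit to the comb is a traverse of $P$
  from left to right.  The part that follows its last visit is a traverse of
  $P$ from right to left.  By Remark~\ref{R:disjoint} applied to $Q$,
  different passages give different traverses.  Hence there are at most
  $N_x(P)/2$ deep passages.

  The passages of $P'=Q^\varphi$ are the lifts of the passages of $Q$, and
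  the latter do not depend on $\varphi$.  A passage $\gamma$ of $Q$ has two
  lifts, and they are traverses exactly when
  $\langle\varphi,\pi(\gamma)\rangle=1$.  This cannot happen if
  $\pi(\gamma)=0$, and in particular it cannot happen unless $\gamma$ is
  deep.  If $\pi(\gamma)\neq0$, it has probability $2^{k-1}/(2^k-1)$.
  Therefore
  \[
  \E N_x(P')\le 2\cdot\frac{N_x(P)}2\cdot\frac{2^{k-1}}{2^k-1}.\qedhere
  \]
\end{proof}

\subsection{An illustrative example: the Grigorchuk groups}

This example is not used in the proofs, but it explains the choice of
parameters below.  A Grigorchuk group acts on the binary rooted tree and is
generated by an involution and a copy of the Klein group $\F_2^2$.  Its
Schreier graph at level $j+1$ consists of two copies of the graph at level
$j$, joined at one end.  At the junction the Klein group acts through one of
its three non-trivial homomorphisms to $\F_2$.  A non-trivial element of the
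Klein group is killed by one of the three, and then the corresponding walk
makes a U-turn; see \cite{BNZ}.

In our setting this corresponds to folding with $k=2$ at every stage.  After
$j$ folds the piece has $O(2^j)$ vertices, and Lemma~\ref{L:fold} bounds the
expected number of traverses by $2T(2/3)^j$.  The rest of the argument would
then give the exponent $1+\log_23\approx2.58$ in Theorem~\ref{T:UTS}.

To reach the exponent $3$ we need $k$ to grow.  For a group acting on a tree
each level covers the previous one, and the group at the junction is fixed
once and for all.  Lemma~\ref{L:fold} has no such constraint, because
$N_x(P)$ is unaffected by the comb that is glued to $P$.

\subsection{Pieces with few traverses}

Let $R_0$ be a single vertex with two terminals.  For $j\ge0$ let $R_{j+1}$
be the random $(j+2)$-fold of $R_j$, with independent randomness at each
stage.

\begin{prop}\label{P:resistor}
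  The random piece $R_j$ has at most $25\cdot2^j$ vertices, all of degree at
  most three, and its underlying graph is planar.  For every sequence $x$ of
  length $T$,
  \[
  \E N_x(R_j)\le \frac{4T}{2^j}.
  \]
\end{prop}

\begin{proof}
  The number $V_j$ of vertices satisfies $V_0=1$ and
  $V_{j+1}=2\big(V_j+4(j+2)\big)$.  Hence
  \[
  2^{-j}V_j\le1+4\sum_{i\ge0}(i+2)2^{-i}=25.
  \]
  Gluing and covering do not change degrees.

  A double cover of a comb consists of two copies of the path
  $u_1,\dots,u_k$ together with, for each $i$, either two pendant triangles
  or a hexagon joined to both copies of $u_i$.  It can be drawn as a ladder
  with the hexagons on its rungs, so it is planar.  Joining disjoint planar
  graphs by an edge preserves planarity, so $R_j$ is planar by induction.

  Finally, we apply Lemma~\ref{L:fold} conditionally on $R_i$ for each $i<j$.
  With \eqref{E:trivial} this gives
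  \[
  \E N_x(R_j)\le 2T\cdot2^{-j}\prod_{i\ge0}\big(1-2^{-(i+2)}\big)^{-1}.
  \]
  The product is at most $2$, because $\sum_{i\ge0}2^{-(i+2)}=1/2$.
\end{proof}

We now pass from all walks to a single one by choosing the starting point
uniformly, as in \cite[Section 5]{AAMV}.  Let $L$ be a piece with one
terminal.  Let $M_j(L)$ be the random map obtained from $R_j$ by gluing $L$ to
its left terminal and a single vertex $z$ to its right terminal.  The vertex
$z$ has degree one.  A \emph{round trip} of a walk in $M_j(L)$ is a segment
between two consecutive visits to $z$ during which the walk visits $L$.

\begin{lemma}\label{L:trips}
  Let $D$ be the number of darts of $M_j(L)$, which is not random.  Given
  $M_j(L)$, choose a starting dart uniformly.  Then the expected number of
  round trips of the walk directed by $x$ is at most $2T/(2^jD)$.
\end{lemma}

\begin{proof}
  A round trip contains a traverse of $R_j$ in each direction.  Different
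  round trips of one walk contain different traverses.  So do round trips of
  walks with different starting darts, since by \eqref{E:walk} such walks
  never occupy the same dart at the same time.  Hence the $D$ walks together
  make at most $N_x(R_j)/2$ round trips.  Now divide by $D$ and use
  Proposition~\ref{P:resistor}.
\end{proof}

\subsection{Hiding a set in a double cover}

Let $G$ be a connected graph with a set of switches $K$, let $Z$ be a set of
vertices, and let $\gamma$ be a finite walk in $G$.  Let $\ell$ be the number
of segments of $\gamma$ between consecutive visits to $Z$ that cross a switch.
The next lemma is the linear algebra argument of \cite{BRT,Tom}, stated with
the probabilities that we need.

\begin{lemma}\label{L:hide}
  Let $(G,K,Z,\gamma)$ be random.  Suppose that $\lambda\geq0$ satisfies
  $\E\ell\le\lambda$, and that $|K|>2\lambda$ always.  Given these data, let
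  $G^\varphi$ be a random double cover and let $\eps$ be an independent
  uniform element of $\F_2$.  Then the lift of $\gamma$ that starts on sheet
  $0$ avoids $Z\times\{\eps\}$ with probability at least
  $\frac18\,4^{-\lambda}$.
\end{lemma}

\begin{proof}
  By Markov's inequality, $\ell\le2\lambda$ with probability at least $1/2$.
  Condition on data for which this holds, so that $\ell\le|K|-1$.  Among the
  segments between consecutive visits to $Z$, at most $\ell$ have a non-zero
  parity vector.  The vectors orthogonal to all of these form a subspace of
  $\F_2^K$ of dimension at least $|K|-\ell\ge1$.  The probability that
  $\varphi$ lies in this subspace is at least
  \[
  \frac{2^{|K|-\ell}-1}{2^{|K|}-1}\ge2^{-\ell-1}\ge\tfrac12\,4^{-\lambda}.
  \]
  In that case all visits of the lifted walk to $Z\times\F_2$, if there are
  any, take place on one sheet.  With probability $1/2$, the sheet $\eps$ is
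  the other one.
\end{proof}

\section{Proof of Theorems~\ref{T:UTS} and~\ref{T:prob}}\label{S:UTS}

Throughout this section we fix $d\ge3$.

\subsection{From maps to regular graphs}\label{S:regular}

Let $B$ be the complete bipartite graph on the vertices $p_i,q_i$, where
$i\in\Z/d\Z$.  It is properly coloured by giving the edge $\{p_i,q_{i'}\}$ the
colour $i+i'$.  Choose two different edges $e_a,e_r$ of $B$, and let $B'$ be
the graph obtained by removing them.  Since $B$ is $d$-edge-connected, $B'$ is
connected.  The number of its edges outside a spanning tree is
\begin{equation}\label{E:rank}
  (d^2-2)-(2d-1)=(d-1)^2-2\ge d^2/5.
\end{equation}

Let $M$ be a map.  We define a graph $G(M)$ whose vertices are the pairs
$(v,\xi)$, with $v$ a vertex of $B$ and $\xi$ a dart of $M$.  For each edge
$e=\{p_i,q_{i'}\}$ of $B$ and each dart $\xi$ there is an edge
\[
\{(p_i,\xi),(q_{i'},\xi\cdot g_e)\},\qquad\text{where}\quad
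g_e=\begin{cases}a&\text{if }e=e_a,\\ r&\text{if }e=e_r,\\
\mathrm{id}&\text{otherwise,}\end{cases}
\]
and it has the same colour as $e$.  The graph $G(M)$ covers $B$, so it is
simple, $d$-regular and properly coloured.  For every dart $\xi$ it contains a
copy $B'\times\{\xi\}$ of $B'$, which we call a \emph{block}.  Blocks are
connected and $\langle a,r\rangle$ is transitive on darts, so $G(M)$ is
connected.  For the same reason it remains connected if each block is replaced
by a spanning tree of that block.

Let $w$ be a word of length $T$, and consider the walk that it directs in $B$
from $p_0$.  Write down $a$ whenever this walk crosses $e_a$.  Write down $r$
or $r^{-1}$ whenever it crosses $e_r$, according to whether it goes from the
$p$ side to the $q$ side or back.  The result has the form
\[
r^{x_1}a\,r^{x_2}a\cdots r^{x_S}a\,r^{y},
\]
where $S$ is the number of crossings of $e_a$.  We call $x=(x_1,\dots,x_S)$
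the \emph{induced sequence}.  It depends on $w$, $e_a$ and $e_r$, but not on
$M$.  Let $S_t$ be the number of crossings of $e_a$ in the first $t$ steps.

\begin{claim}\label{C:induced}
  Let $\xi_0,\dots,\xi_S$ be a walk directed by $x$ in $M$, and let
  $(v_t,\eta_t)_{0\le t\le T}$ be the walk directed by $w$ in $G(M)$ from
  $(p_0,\xi_0)$.  Then $\eta_t$ and $\xi_{S_t}$ are darts at the same vertex
  of $M$, for every $t$.
\end{claim}

\begin{proof}
  By the definition of $G(M)$, the dart $\eta_t$ is the image of $\xi_0$ under
  the letters written down in the first $t$ steps.  By \eqref{E:walk} this is
  the image of $\xi_{S_t}$ under a power of $r$.
\end{proof}

\subsection{The probability of missing a block}

We choose the switches of $G(M)$ inside the blocks.  In a double cover of
$G(M)$, a block that contains no switch lifts to two copies of $B'$, which we
also call blocks.

\begin{prop}\label{P:block}
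  Let $n\ge324d$.  There is a random connected, properly coloured $d$-regular
  graph whose number of vertices is even and at most $n$, with a random
  starting vertex and a random block, such that the following holds.  For
  every word $w$ of length $T\le10^{-10}dn^3$, the walk directed by $w$ avoids
  the block with probability at least $\frac18\exp(-10^6T/n^2)$.
\end{prop}

Theorem~\ref{T:prob} follows by taking any vertex of the block as the target.

\begin{proof}[Proof of Proposition~\ref{P:block}]
  Let $k=2^j$ be the largest power of two with $324dk\le n$, so that
  \begin{equation}\label{E:dk}
    dk>n/648.
  \end{equation}
  Let $L$ be a path on $k$ vertices with a terminal at one end, and let
  $M=M_j(L)$.  This map has at most $k+25k+1\le27k$ vertices, all of degree at
  most three, and at least $k$ edges.  Hence its number $D$ of darts satisfies
  $2k\le D\le81k$.  Let $\xi_0$ be a uniform dart of $M$.

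  Independently of $(M,\xi_0)$, let $(e_a,e_r)$ be a uniform ordered pair of
  different edges of $B$, and put $G=G(M)$.  Fix a spanning tree of $B'$.  Let
  $K$ consist of the edges outside this tree in all the blocks
  $B'\times\{\xi\}$ for which $\xi$ is a dart at a vertex of $L$.  This is a
  set of switches by Section~\ref{S:regular}, and \eqref{E:rank} gives
  \[
  |K|\ge kd^2/5.
  \]
  Let $Z$ be the vertex set of the block $B'\times\{\zeta\}$, where $\zeta$ is
  the unique dart at $z$.  This block contains no switch.

  The required graph is the random double cover $G^\varphi$.  It has
  $4dD\le324dk\le n$ vertices.  The starting vertex is the lift of
  $(p_0,\xi_0)$ to sheet $0$, and the block is the one on $Z\times\{\eps\}$,
  with $\eps$ uniform and independent.  None of these choices involves $w$.

  Now let $\gamma$ be the walk directed by $w$ in $G$ from $(p_0,\xi_0)$.
  Suppose that $t<t'$ are consecutive times at which $\gamma$ is in $Z$, and
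  that $\gamma$ crosses a switch between them.  By Claim~\ref{C:induced}, the
  walk directed by the induced sequence in $M$ is at $z$ at times $S_t$ and
  $S_{t'}$, and visits $L$ in between.  So it makes a round trip during
  $[S_t,S_{t'}]$.  The intervals that come from different pairs $t<t'$ have
  disjoint interiors.  Hence the number $\ell$ of Lemma~\ref{L:hide} is at most
  the number of round trips in $M$.

  The induced sequence is independent of $(M,\xi_0)$, so
  Lemma~\ref{L:trips} gives
  \[
  \E[\ell\mid e_a,e_r]\le\frac{2S}{kD}\le\frac{S}{k^2}.
  \]
  The walk directed by $w$ in $B$ is deterministic and $e_a$ is uniform among
  $d^2$ edges.  Thus $\E S=T/d^2$, and
  \[
  \E\ell\le\lambda:=\frac{T}{(dk)^2}.
  \]
  By \eqref{E:dk} and $10\cdot648^3<10^{10}$ we have $T<d(dk)^3/10$, that is,
  $2\lambda<kd^2/5\le|K|$.  Lemma~\ref{L:hide} now shows that the walk avoids
  the block with probability at least
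  \[
  \tfrac18\,4^{-\lambda}\ge\tfrac18\,4^{-648^2\,T/n^2}
  \ge\tfrac18\exp(-10^6T/n^2).\qedhere
  \]
\end{proof}

\subsection{Adjusting the number of vertices}

The definition of $U(d,n)$ asks for exactly $n$ vertices.  As in \cite{BRT},
we place the missing vertices behind an edge that the walk does not use.

\begin{proof}[Proof of Theorem~\ref{T:UTS}]
  If $n<648d$, then $d^2n^2\ge dn^3/648$ and the theorem follows from
  \eqref{E:BRT}.  So assume that $n\ge648d$, and let $w$ be a word of length at
  most $10^{-10}d\lfloor n/2\rfloor^3$.  We show that $w$ is not universal.

  Apply Proposition~\ref{P:block} with $\lfloor n/2\rfloor$ in place of $n$.
  It gives a connected labelled $d$-regular graph $G_1$ with an even number
  $n_1\le n/2$ of vertices, and a starting vertex from which the walk avoids
  some block.  By \eqref{E:rank} the block contains a cycle.  Let
  $\{u_1,v_1\}$ be an edge of that cycle.

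  Put $n_2=n-n_1$.  Then $n_2>d$ and $dn_2$ is even.  Let $G_2$ be the Cayley
  graph of $\Z/n_2\Z$ with generators $\pm1,\dots,\pm\lfloor d/2\rfloor$,
  together with $n_2/2$ if $d$ is odd.  It is connected and $d$-regular.  Label
  it arbitrarily, and let $\{u_2,v_2\}$ be an edge that lies on a cycle.

  In the disjoint union of $G_1$ and $G_2$, replace $\{u_1,v_1\}$ and
  $\{u_2,v_2\}$ by $\{u_1,u_2\}$ and $\{v_1,v_2\}$.  At each of the four
  vertices, give the new edge the number of the old one.  The result is a
  connected labelled $d$-regular graph with exactly $n$ vertices.  The walk
  never visited $u_1$ or $v_1$, so it is unchanged, and it does not visit all
  vertices.
\end{proof}

\section{Proof of Theorem~\ref{T:UXS}}\label{S:UXS}

Exploration sequences act on maps directly, so here we can place the switches
in the piece $L$.

\subsection{Lower bounds}

\begin{prop}\label{P:UXS}
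  Let $L$ be a piece with one terminal that has a set $K$ of $k$ switches, and
  let $j\ge0$.  For every sequence $x$ of length $T<2^{j-1}k^2$ there is a
  connected double cover of some realisation of $M_j(L)$, and a starting dart
  in it, such that the walk directed by $x$ misses a vertex.
\end{prop}

\begin{proof}
  The set $K$ is also a set of switches in $M_j(L)$, and this map has at least
  $2k$ darts.  Take $Z=\{z\}$ and a uniform starting dart.  A segment between
  consecutive visits to $z$ that crosses a switch is a round trip.  Hence
  Lemma~\ref{L:trips} gives $\E\ell\le\lambda:=T/(2^jk)$.  The assumption on
  $T$ says that $2\lambda<k$.  By Lemma~\ref{L:hide}, the lifted walk misses a
  lift of $z$ with positive probability.
\end{proof}

We first bound $X(n,m)$ from below.  By adjusting $c$ we may assume that
$n\ge208$.  Let $j$ be the largest integer with $26\cdot2^j\le n/8$, so that
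$2^j>n/416$.  The number $V_j$ of vertices of $R_j$ satisfies $V_j+1\le n/8$.
Put
\[
v=\lfloor n/8\rfloor,\qquad
e=\min\Big\{\lfloor m/4\rfloor,\binom v2\Big\}.
\]
Since $m\ge n$ and $v\geq5$ we have $e\ge2v$.  Since $v-1\ge n/10$ and
$m\le n^2/2$ we also have $e\ge m/100$.  Let $L$ be any connected graph with
$v$ vertices and $e$ edges, with a terminal added and with arbitrary cyclic
orders.  The edges outside a spanning tree form a set of
\[
k=e-v+1\ge e/2\ge m/200
\]
switches.  A double cover of $M_j(L)$ has $2(v+V_j+1)\le n$ vertices, and at
most $2e+3(V_j+1)\le m/2+3n/8\le m$ edges.  Proposition~\ref{P:UXS} therefore
gives
\[
X(n,m)\ge2^{j-1}k^2\ge\frac{n}{832}\Big(\frac m{200}\Big)^2.
\]

For planar graphs we may assume that $n\ge60$.  Let $k=2^j$ be the largest
power of two with $60k\le n$, and take $L=C_k$ with its marked edges as
switches.  A double cover of $M_j(L)$ has at most $2(4k+25k+1)\le n$ vertices,
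all of degree at most three.  It is obtained by gluing a double cover of a
comb, two copies of $R_j$ and two single vertices, so it is planar by the proof
of Proposition~\ref{P:resistor}.  By Proposition~\ref{P:UXS}, a universal
sequence has length at least $k^3/2\ge\frac12(n/120)^3$.

\subsection{Upper bounds}

For completeness we recall the argument of \cite{AKLLR}.  Let the $x_t$ be
independent and uniform in $\{1,\dots,n!\}$.  On a map with at most $n$
vertices they direct a simple random walk.  If the map has at most $m$ edges,
then the expected time to visit all vertices is at most $2mn$ from any starting
point \cite{AKLLR}.  By Markov's inequality and the Markov property, some
vertex is still unvisited after $4mnh$ steps with probability at most $2^{-h}$.
Hence a class has a universal sequence of length $4mnh$ as soon as $2^h$
exceeds the number of isomorphism types of its maps with a distinguished dart.

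A map with $m'\le m$ edges is described by a permutation $r$ of $2m'$ darts,
the involution $a$ being fixed in advance.  So in general we can take
$h=O(m\log n)$, which gives $X(n,m)=O(nm^2\log n)$.

Up to isomorphism there are $2^{O(n)}$ connected planar graphs with at most $n$
vertices \cite{Tut}.  If all degrees are at most three, then such a graph has
at most $3n/2$ edges and at most $2^n$ choices of cyclic orders.  In this case
$h=O(n)$ suffices, which gives a universal sequence of length $O(n^3)$.  This
completes the proof of Theorem~\ref{T:UXS}.\qed

\end{document}
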